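\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ol}{\overline}
\newcommand{\bdy}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title{A combinatorial Riemann mapping theorem for $\CLE_\kappa$ with $\kappa\in(4,8)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

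\begin{document}
\maketitle

\begin{abstract}
For $\kappa\in(4,8)$ the loops of the conformal loop ensemble $\CLE_\kappa$ touch one another, and a topological rectangle $Q$ can be crossed by following finitely many arcs of loops. Let $T_n(Q)$ be the least total number of arcs from which one can build $n$ disjoint crossings. We prove that $T_n(Q)/n^2$ converges to a constant multiple of the extremal length of $Q$, and that the optimal crossings converge to the horizontal lines of the conformal map from $Q$ to a rectangle. Riemann maps can therefore be computed by counting in a single sample of $\CLE_\kappa$, using only the knowledge of which arcs meet. The same holds for space-filling $\SLE_\kappa$ with $\kappa>4$. No formula of this kind exists for simple $\CLE$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec-intro}

The conformal loop ensemble $\CLE_\kappa$, $\kappa\in(8/3,8)$, is a random countable family of non-crossing loops, introduced by Sheffield \cite{She} to describe the joint scaling limit of all interfaces in a critical planar lattice model. Its loops are simple and disjoint when $\kappa\le4$ \cite{SW}. When $\kappa\in(4,8)$, a range which includes percolation at $\kappa=6$, they touch themselves and each other. We always consider the nested version.

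The law of $\CLE_\kappa$ depends only on the conformal structure of the underlying surface. On the Riemann sphere this was shown by Kemppainen and Werner \cite{KW} for $\kappa\le4$ and by Gwynne, Miller and Qian \cite{GMQ} for $\kappa\in(4,8)$. The present paper concerns the inverse problem. A loop-decorated planar map, or a surface glued together from pieces, comes with a pattern of loops but without coordinates. Given such a pattern, and nothing else, can one \emph{compute} the conformal structure in which it is a $\CLE$? We show that for $\kappa\in(4,8)$ one can, by solving a simple counting problem.

A \emph{quad} $Q$ is a closed Jordan domain with marked left, right, bottom and top sides. There is a unique number $\lambda(Q)>0$, the extremal length, for which some conformal or anticonformal map takes $Q$ onto $[0,\lambda(Q)]\times[0,1]$ and respects the sides. We write $h_Q$ for the imaginary part of this map. The dual quad $Q^*$ is obtained by exchanging left with bottom and right with top. Then $\lambda(Q^*)=1/\lambda(Q)$, and the real part of the map is $\lambda(Q)h_{Q^*}$.

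Given a loop configuration, a \emph{crossing} of $Q$ is a path in $Q$ from the left side to the right side which is a concatenation of finitely many arcs of loops. Its \emph{cost} is the number of arcs. We set
\[
T_n(Q):=\text{the least total cost of $n$ pairwise disjoint crossings of $Q$}.
\]
No distance, area or time parameterization enters this definition. It is unchanged if one homeomorphism is applied to both $Q$ and the loops.

\begin{thm}\label{thm-main}
Fix $\kappa\in(4,8)$ and consider a whole-plane $\CLE_\kappa$. There is a deterministic constant $\cc=\cc(\kappa)\in(0,\infty)$ such that for every quad $Q$,
\begin{equation}\label{eqn-main}
\lim_{n\to\infty}\frac{T_n(Q)}{n^2}=\cc\,\lambda(Q)\qquad\text{in $L^1$.}
\end{equation}
In particular, $\sqrt{T_n(Q)/T_n(Q^*)}\to\lambda(Q)$ in probability.
\end{thm}

The optimal crossings give the conformal map itself, and one sample serves for all quads.

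\begin{thm}\label{thm-map}
In the same setting, every sequence of integers tending to $\infty$ has a deterministic subsequence along which, almost surely, the following holds simultaneously for all quads $Q$.
\begin{enumerate}
\item $T_n(Q)/n^2\to\cc\,\lambda(Q)$.
\item Let $P^n_1,\dots,P^n_n$ be disjoint crossings of $Q$, listed from bottom to top, with total cost $(1+o(1))T_n(Q)$. Then for each compact subset $K$ of the interior of $Q$,
\[
\max_{1\le i\le n}\ \sup_{z\in P^n_i\cap K}\ \bigl|h_Q(z)-i/n\bigr|\to0 .
\]
\end{enumerate}
\end{thm}

Both theorems also hold for whole-plane space-filling $\SLE_\kappa$, $\kappa>4$, with segments of the curve as the arcs. Theorem~\ref{thm-map} is a conformally invariant statement and covers random quads. It therefore passes to interior quads for $\CLE_\kappa$ in a simply connected domain, and for the annulus ensemble of \cite[Theorem 1.2]{GMQ}, since each of these is a conformal image of part of a whole-plane $\CLE_\kappa$. We do not know the value of $\cc$, and we do not prove almost sure convergence along the full sequence.

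As a consequence, the Riemann sphere is encoded by the arcs of a $\CLE_\kappa$, regarded as an abstract system of sets.

\begin{cor}\label{cor-rigid}
Let $\Gamma$ and $\Gamma'$ be whole-plane $\CLE$s with parameters $\kappa,\kappa'\in(4,8)$, coupled in any way. Almost surely, every bijection $\bigcup\Gamma\to\bigcup\Gamma'$ which carries the arcs of $\Gamma$ onto the arcs of $\Gamma'$ is the restriction of a M\"obius transformation or of its complex conjugate. Almost surely no such bijection exists if $\kappa\ne\kappa'$.
\end{cor}

The restriction $\kappa>4$ cannot be dropped, whatever topological quantity one counts. The next statement is a quick consequence of a theorem of Whyburn \cite{Why}.

\begin{prop}\label{prop-simple}
Any two whole-plane $\CLE$s with parameters in $(8/3,4]$ are a.s.\ related by a homeomorphism of the sphere.
\end{prop}

Yearwood \cite{Yea} showed that the topology of $\SLE_\kappa$ is random for $\kappa>4$: two independent samples are a.s.\ not homeomorphic. Other earlier work recovers conformal structure from richer data. The mating-of-trees theorem \cite[Theorem 1.11]{DMS} uses quantum lengths and areas, and it is made constructive by the Tutte embedding of \cite{GMS}, in which the cells have equal quantum area. The welding uniqueness theorem of \cite{MMQ} concerns maps already known to be conformal off an $\SLE$ curve. The Cardy embedding of \cite{HS} uses crossing probabilities, and so averages over all percolation configurations on a given surface. In Theorems~\ref{thm-main} and~\ref{thm-map} there is one configuration and no measure.

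Our results are analogous to the convergence of circle packings to the Riemann map \cite{RS} and to Cannon's combinatorial Riemann mapping theorem \cite{Can}. Those theorems start from a sequence of finer and finer decompositions of the domain. A $\CLE$ supplies no preferred decomposition, and here the optimizer chooses its own scale at each point.

\subsection*{Overview of proof strategy: a Thomson principle for arcs}

Suppose that disjoint paths pass through a region with spacing $1/j$. Arcs much longer than $1/j$ are then too scarce to be of use, so each path needs of order $j$ arcs per unit length. The cost per unit area is thus of order $j^2$, and rotation invariance suggests that the constant does not depend on the direction. Minimizing $\int j^2$ over flows of given strength is Thomson's variational problem for extremal length.

We make this precise for any random system of arcs which is invariant under similarities, is mixing, and satisfies two first moment bounds (Definition~\ref{def-regular}). Section~\ref{sec-regular} verifies these conditions. For $\CLE_\kappa$ the main work is to bound the expected cost of a single crossing, which we do with the Markov property of \cite{GMQ} and a harmonic measure argument.

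Section~\ref{sec-homog} proves the theorems. We define $\cc$ using long rectangles. The upper bound comes from laying small rectangles along the level lines of $h_Q$ and splicing their crossings together. The splicing rests on a version of Pym's linkage theorem \cite{Pym}, proved by the fixed point method for stable matchings (see \cite{DT,Fle}). For the lower bound we first show that a long rectangle is unlikely to be crossed cheaply, since otherwise splicing would improve on $\cc$. We then view the crossings as level lines of a function and apply the blow-up method of Fonseca and M\"uller \cite{FM}. The overall scheme is that of stochastic homogenization \cite{DM}.

Appendix~\ref{sec-top} contains the topological arguments for Corollary~\ref{cor-rigid} and Proposition~\ref{prop-simple}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $\D$ for the unit disk, $B(z,r)$ for an open disk, and $R_a:=[0,a]\times[0,1]$. The letter $C$ denotes a finite deterministic constant which may change from line to line. A curve and its range are denoted by the same symbol, and disjointness always refers to ranges.

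\subsection{Basic definitions for arcs and quads}\label{sec-def}

An \emph{arc system} $\A$ is a countable family of continuous, nowhere constant curves in $\C$, each parameterized by a circle or by $\R$. An \emph{arc} is the restriction of one of these curves to a compact parameter interval, run in either direction. A loop traversed once counts as an arc.

A \emph{path} is a concatenation of finitely many arcs, and its cost is their number. Its \emph{junctions} are the points where one arc ends and the next begins, counted with multiplicity. Passing to a sub-path does not increase the cost. A \emph{chain} is a finite family of arcs with connected union. Any two points of a chain of $m$ arcs are joined inside it by a path of cost at most $m$. Hence $T_n(Q)$ could equally be defined with chains, and it depends only on the ranges of the arcs. The event $\{T_n(Q)\le m\}$ is analytic, so it is measurable for the completed $\sigma$-algebra.

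For an open set $W$ and $\delta>0$, let $N(W,\delta)$ be the largest number of pairwise disjoint arcs in $W$ with diameter greater than $\delta$.

By the Schoenflies theorem, every quad has the form $Q=\Psi([0,1]^2)$ for a homeomorphism $\Psi$ of $\C$. For $|t|<1/2$ put
\[
Q^t:=\Psi\bigl([-t,1+t]\times[t,1-t]\bigr).
\]
We use Rad\'o's theorem \cite[Theorem 2.11]{Pom} in the following form. If the four sides of a sequence of quads converge uniformly, as curves, to the sides of $Q$, then the extremal lengths converge to $\lambda(Q)$ and the functions $h$ converge to $h_Q$ locally uniformly in the interior. In particular $\lambda(Q^t)\to\lambda(Q)$ as $t\to0$. For $t>0$, every crossing of a quad sufficiently close to $Q^t$ contains a crossing of $Q$.

\subsection{Space-filling SLE and whole-plane CLE}\label{sec-sle}

Let $\kappa>4$ and let $\eta:\R\to\C$ be whole-plane space-filling $\SLE_\kappa$ from $\infty$ to $\infty$, parameterized by area. Facts 1, 3 and 4 below can be found in \cite[Sections 1.2.3 and 4.3]{IG4}, \cite[Section 1.4.1]{DMS} and \cite[Section 3.6]{GHS}. For $z\in\Q^2$ let $t_z$ be the time at which $\eta$ hits $z$. These times are dense in $\R$.

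\begin{enumerate}
\item Modulo parameterization, $\eta$ is a translation equivariant function of a whole-plane Gaussian free field $\Phi$ taken modulo $2\pi\chi$, where $\chi=\sqrt\kappa/2-2/\sqrt\kappa$. Its law is invariant under the similarities $z\mapsto az+b$.
\item Fix a disk $B$. Except on an event whose probability decays faster than every power of $\ep$, each segment of $\eta$ in $B$ with diameter at least $\ep^{1/2}$ contains a disk of radius $\ep$ \cite[Proposition 3.4 and Remark 3.9]{GHM}.
\item For $y\in\Q^2$, the curve fills the components of $\C\setminus\eta((-\infty,t_y])$ one at a time. That is, between two visits to one component it visits no other.
\item Let $\kappa\in(4,8)$. For $z\in\Q^2$ and $t<t_z$, let $D_z(t)$ be the component of $\C\setminus\eta((-\infty,t])$ containing $z$. Parameterizing $\eta$ by the conformal radius of $D_z(t)$ amounts to restricting it to
\[
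S_z:=\{t<t_z:\ \eta((t',t])\text{ meets }D_z(t')\text{ for every }t'<t\}.
\]
The resulting curves $\eta_z$ form the whole-plane branching $\SLE_\kappa(\kappa-6)$ process.
\end{enumerate}

Whole-plane $\CLE_\kappa$ is built from this branching process \cite{She}, \cite[Section 2.3]{GMQ}, and so is also a translation equivariant function of $\Phi$. Its law is invariant under similarities. In the construction each loop has a starting time, and every arc whose parameter interval avoids this time is a segment of some $\eta_z$. The range of such an arc is therefore $\eta(S_z\cap[a,b])$ for some $z,a,b$.

For $\kappa\in(4,8)$, a $\CLE_\kappa$ in $\D$ has only finitely many loops with diameter above any given positive number \cite[Theorem 1.17]{IG4}. The same is true of the loops of a whole-plane $\CLE_\kappa$ which meet a given compact set. We use the Markov property \cite[Lemmas 3.1 and 3.2]{GMQ}: if $K\subset\ol\D$ is a deterministic continuum meeting $\bdy\D$, then given the loops which meet $K$, the others form independent $\CLE_\kappa$'s in the components of $\D$ minus the closure of the union of those loops.

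\begin{lem}\label{lem-markov}
Let $R$ be an open rectangle, and let $F$ be the union of $\bdy R$ and the loops of a whole-plane $\CLE_\kappa$ which meet $\bdy R$. Given these loops, the other loops in $\ol R$ form independent $\CLE_\kappa$'s in the components of $R\setminus F$.
\end{lem}
\begin{proof}
By \cite[Lemma 2.9]{GMQ}, we can choose a loop surrounding $0$ so that the component $D\ni0$ of its complement contains $\ol R$ with probability as close to $1$ as we like, and so that given $D$ the loops in $\ol D$ form a $\CLE_\kappa$ in $D$. Apply the Markov property in $D$, with $K$ the union of $\bdy R$ and a segment outside $R$ joining it to $\bdy D$. A loop which meets both $K$ and $R$ must meet $\bdy R$, so the conditional law inside $R$ depends only on $F$.
\end{proof}

\subsection{Regular arc systems}

\begin{defn}\label{def-regular}
A random arc system is \emph{regular} if the following hold.
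\begin{enumerate}
\item[(R1)] Its law is invariant under similarities and mixing under translations.
\item[(R2)] $\E N(B,\delta)<\infty$ for every disk $B$ and every $\delta>0$.
\item[(R3)] $\E T_1(R_a)<\infty$ for every $a>0$.
\end{enumerate}
\end{defn}

Theorems~\ref{thm-main} and~\ref{thm-map}, and their analogs for $\eta$, follow from the next two statements.

\begin{thm}\label{thm-regular}
Whole-plane $\CLE_\kappa$ for $\kappa\in(4,8)$ and whole-plane space-filling $\SLE_\kappa$ for $\kappa>4$ are regular arc systems.
\end{thm}

\begin{thm}\label{thm-general}
The conclusions of Theorems~\ref{thm-main} and~\ref{thm-map} hold for every regular arc system, with a constant $\cc\in(0,\infty)$ depending on its law.
\end{thm}

\section{CLE is a regular arc system}\label{sec-regular}

We prove Theorem~\ref{thm-regular}. Section~\ref{sec-eta} treats (R1) and space-filling $\SLE$. Section~\ref{sec-packing} proves (R2) for $\CLE$, with all moments, and Sections~\ref{sec-chain} and~\ref{sec-cross} use this to prove (R3).

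\subsection{Mixing and space-filling SLE}\label{sec-eta}

For (R1) it suffices to check that $\Phi$ is mixing. The functions $e^{i(\Phi,f)}$, with $f\in C_c^\infty(\C)$ and $\chi\int f\in\Z$, span a dense subspace of $L^2$. They have mean zero unless $\int f=0$. Consider $\E e^{i(\Phi,f+g(\cdot-b))}$ as $|b|\to\infty$. It vanishes if $\int f+\int g\ne0$. It tends to $0$ if $\int f=-\int g\ne0$, because the variance diverges. It tends to the product of the means if $\int f=\int g=0$, because the covariance tends to $0$. This proves mixing.

\begin{lem}\label{lem-cover}
Fix a disk $B$ and $\delta>0$. The set $\eta^{-1}(\ol B)$ can be covered by $m$ disjoint intervals whose images have diameter at most $\delta$, where $m=m(B,\delta)$ has finite moments of all orders.
\end{lem}
\begin{proof}
Start each half-open interval at the first time in $\eta^{-1}(\ol B)$ not yet covered, and end it when its image reaches diameter $\delta$. All the images lie in a fixed disk $B'$. On the event of Fact 2 for $B'$, with $\ep\le\delta^2$, each interval has length at least $\pi\ep^2$. Their total length is at most the area of $B'$. So $\P[m>C\ep^{-2}]$ decays faster than every power of $\ep$.
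\end{proof}

A segment of $\eta$ in $B$ with diameter greater than $\delta$ contains the image of an endpoint of one of these intervals. Hence $N(B,\delta)\le2m$ for $\eta$. Now take $B\supset R_a$ and $\delta=1/4$. The closed segments which meet $[0,a]\times\{1/2\}$ form a chain in $\R\times(0,1)$, so $T_1(R_a)\le m$. Thus $\eta$ is regular.

For the rest of this section, $\kappa\in(4,8)$ and the arcs are those of a $\CLE_\kappa$.

\subsection{Disjoint arcs of CLE}\label{sec-packing}

\begin{prop}\label{prop-packing}
For whole-plane $\CLE_\kappa$, the variable $N(B,\delta)$ has finite moments of all orders.
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{eqn-unlink}
t\in S_w,\quad u\in S_z,\quad t<u<t_w\qquad\Longrightarrow\qquad t\in S_z .
\end{equation}
Let $t'<t$ be the hitting time of a rational point. The curve visits $D_w(t')$ during $(t',t]$. It visits $D_z(t)\subset D_z(t')$ during $(t,u]$. It is in $D_w(t')$ again at time $t_w$. By Fact 3, $D_z(t')=D_w(t')$, so $\eta((t',t])$ meets $D_z(t')$. Such times $t'$ are dense and $D_z(\cdot)$ is decreasing, which gives \eqref{eqn-unlink}.

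Consider a family of disjoint arcs in $B$ with diameter greater than $\delta$. Each has a sub-arc of diameter greater than $\delta/2$ with range $\eta(S)$, where $S=S_z\cap[a,b]$ for some $z,a,b$. Take the intervals of Lemma~\ref{lem-cover} with $\delta/10$ in place of $\delta$. Since $\eta(S)$ is connected, $S$ meets at least four of them.

Suppose that the sets $S\subset S_z$ and $S'\subset S_w$ of two different arcs meet the same four intervals. Then there are $s<t<u<v$ with $s,u\in S$ and $t,v\in S'$. By \eqref{eqn-unlink}, $t\in S_z\cap[s,u]\subset S$. So $\eta(t)$ lies on both arcs, which is impossible. Hence $N(B,\delta)\le m(B,\delta/10)^4$.
\end{proof}

\subsection{Chains of loops}\label{sec-chain}

The exploration in the next proof is modeled on the proof of \cite[Lemma 3.2]{GMQ}. For a $\CLE_\kappa$ in a domain containing $w$, let $\gamma_w$ denote the outermost loop surrounding $w$.

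\begin{lem}\label{lem-chain}
Consider a $\CLE_\kappa$ in $\D$.
\begin{enumerate}
\item Let $I\subset\bdy\D$ be a closed arc with harmonic measure $a$ from $0$. The least number of loops in a chain meeting both $I$ and $\gamma_0$ has mean at most $C/a$.
\item If $|x|\le1/2$, the least number of loops in a chain meeting both $\gamma_0$ and $\gamma_x$ has mean at most $C$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\kappa>4$, the probability $p$ that $\gamma_0$ touches $\bdy\D$ is positive \cite[Lemma A.3]{GMQ}. By rotation invariance, $\gamma_0$ meets $I$ with probability at least $pa$.

We define continua $Z_0\subset Z_1\subset\cdots$, starting from $Z_0=I$. Let $O_j$ be the component of $\D\setminus Z_j$ containing $0$. Obtain $Z_{j+1}$ by adding to $Z_j$ the loops of the $\CLE_\kappa$ in $O_j$ which meet $Z_j$. By local finiteness, $Z_j\cup\bdy\D$ is a locally connected continuum. So a conformal map $f_j:\D\to O_j$ fixing $0$ extends continuously to $\ol\D$.

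At most one component of $\bdy\D\setminus Z_j$ borders $O_j$, since a crosscut in $O_j$ between two of them would disconnect $Z_j$. Therefore $I_j:=f_j^{-1}(Z_j)$ is a closed arc or the whole circle. Its harmonic measure from $0$ is at least $a$, because $Z_j\supset I$. By the Markov property and induction, the loops in $O_j$ form a $\CLE_\kappa$ given the first $j$ steps. So each step reveals a loop surrounding $0$ with conditional probability at least $pa$.

A loop revealed at step $j$ belongs to a chain of at most $j$ loops which meets $I$. If it surrounds $0$, it lies in the closure of a bounded component of $\C\setminus\gamma_0$, or is $\gamma_0$ itself. In either case the chain meets $\gamma_0$. This proves the first assertion.

For the second, fix four disjoint boundary arcs $J_1,J_2,J_3,J_4$ in cyclic order. Using the first assertion and conformal invariance, join $\gamma_0$ to $J_1$ and $J_3$, and join $\gamma_x$ to $J_2$ and $J_4$. The two resulting chains must intersect.
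\end{proof}

\subsection{The cost of one crossing}\label{sec-cross}

\begin{prop}\label{prop-cross}
For whole-plane $\CLE_\kappa$, we have $\E T_1(R_a)<\infty$ for each $a>0$.
\end{prop}
\begin{proof}
Let $R=(-2,a+2)\times(0,1)$, $\ell=[-1,a+1]\times\{1/2\}$ and $\rho=1/6$. Constants may depend on $a$. We condition on the loops meeting $\bdy R$ and define $F$ as in Lemma~\ref{lem-markov}. As $F$ is a locally connected continuum, conformal maps onto the components of $R\setminus F$ extend continuously to $\ol\D$. For $w\in R\setminus F$, let $\gamma_w$ refer to the $\CLE_\kappa$ in the component containing $w$.

\medskip\noindent\emph{Step 1: strands and clusters.}
A \emph{strand} is an excursion in the open set $R$ of a loop which meets $\bdy R$. The strands cover $F\cap R$. Finitely many of them come within distance $\rho$ of $\ell$, and we call these \emph{long}. A \emph{cluster} is a connected component of the union of the long strands. Let $M-1$ be the largest number of pairwise disjoint long strands. Each long strand contains an arc in $R$ of diameter greater than $\rho$, so $\E M^2<\infty$ by Proposition~\ref{prop-packing}.

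There are at most $M$ clusters. Any two points of a cluster are joined by a chain of at most $2M$ strands, because alternate members of a shortest such chain are disjoint.

\medskip\noindent\emph{Step 2: a cover of $\ell$.}
For a cluster $Z$, let $\omega_Z(w)$ be the probability that Brownian motion from $w$ first hits $F$ in $Z$. Near a point of $F\cap\ell$, the set $F$ coincides with a single cluster. So $\omega_Z$ is continuous on $\ell$ and equals $\mathbf 1_Z$ on $F\cap\ell$.

There is a universal $b>0$ such that, if $w\in\ell$ and $\dist(w,F)\le\rho/2$, then Brownian motion from $w$ hits $F$ before leaving $B(w,\rho)$ with probability at least $b$. Each such $w$ thus belongs to one of the closed sets
\[
V_Z:=\{w\in\ell:\ \dist(w,Z)\le\rho,\ \omega_Z(w)\ge b/M\}.
\]
Fix a finite $\rho/8$-net of $\ell$. Call a net point $x$ \emph{free} if $\dist(x,F)\ge3\rho/8$, and put $V_x:=\ell\cap\ol{B(x,\rho/8)}$. The sets $V_Z$ and $V_x$ together cover $\ell$.

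Since $\ell$ is connected, there is a sequence of distinct clusters and free points $Y_1,\dots,Y_k$, with $k\le M+C$, such that $V_{Y_1}$ and $V_{Y_k}$ contain the left and right endpoints of $\ell$, and there are points $w_i\in V_{Y_i}\cap V_{Y_{i+1}}$. We make these choices as functions of the loops we have conditioned on. A point of $F\cap\ell$ lies in only one set of the cover, so $w_i\notin F$.

\medskip\noindent\emph{Step 3: links.}
Let $w\in V_Y\setminus F$. We claim that $\gamma_w$ is joined by a chain in $\ol R$, whose size has conditional mean at most $CM$, to $Y$ if $Y$ is a cluster and to $\gamma_Y$ if $Y$ is a free point. Let $O$ be the component of $R\setminus F$ containing $w$, and let $f:\D\to O$ be conformal with $f(0)=w$.

If $Y$ is a free point then $B(w,\rho/4)\subset O$. The Schwarz lemma gives $|f^{-1}(Y)|\le1/2$, and the second part of Lemma~\ref{lem-chain} applies.

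Suppose that $Y$ is a cluster. The set $f^{-1}(Y)\subset\bdy\D$ has harmonic measure at least $b/M$. Choose two of its points $x,y$ so that both arcs between them have harmonic measure at least $b/(3M)$. Let $\sigma$ be the image under $f$ of the chord from $x$ to $y$. Close it up by a simple curve $\beta\subset Y$, which is a single point if $f(x)=f(y)$. This gives a Jordan curve in $R$; let $G$ be its interior, so that $\ol G\subset R$.

The two components of $O\setminus\sigma$ lie on opposite sides of this curve. Hence one of the two arcs between $x$ and $y$, call it $I$, satisfies $f(I)\subset\ol G\cap F$. Each point of $f(I)$ lies on a strand, which runs out to $\bdy R$ and so meets $\sigma\cup\beta$. The strand avoids $O$, so it meets $\beta$. The first part of Lemma~\ref{lem-chain} joins $\gamma_w$ to $f(I)$, and one more strand reaches $Y$. This proves the claim.

\medskip\noindent\emph{Step 4: conclusion.}
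Link $\gamma_{w_i}$ to both $Y_i$ and $Y_{i+1}$ for each $i$, and traverse the clusters as in Step 1. A cluster $Y_1$ comes within distance $\rho$ of the left endpoint of $\ell$, and for a free point $Y_1$ the loop $\gamma_{Y_1}$ surrounds $Y_1$. Either way we reach $\{\operatorname{Re}z<0\}$, and in the same way we reach $\{\operatorname{Re}z>a\}$. The resulting chain lies in $\ol R$, contains a crossing of $R_a$, and has conditional mean size at most $CM^2$. Hence $\E T_1(R_a)\le C\,\E M^2<\infty$.
\end{proof}

This completes the proof of Theorem~\ref{thm-regular}.

\section{Regular arc systems compute extremal length}\label{sec-homog}

Throughout this section $\A$ is a regular arc system. After some preparation in Sections~\ref{sec-splice} and~\ref{sec-rough}, we prove the upper bound in Section~\ref{sec-upper}, a lower bound for long rectangles in Section~\ref{sec-long}, and Theorem~\ref{thm-general} in Section~\ref{sec-lower}.

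\subsection{Splicing families of disjoint paths}\label{sec-splice}

\begin{lem}\label{lem-link}
Let $P_1,\dots,P_n$ be pairwise disjoint curves and let $P'_1,\dots,P'_n$ be pairwise disjoint curves, all parameterized by $[0,1]$. Suppose that each $P_i$ meets each $P'_j$. Then there are a permutation $\pi$ and $n$ pairwise disjoint curves, the $i$th of which is an initial segment of $P_i$ followed by a terminal segment of $P'_{\pi(i)}$.
\end{lem}
\begin{proof}
For $s,t\in[0,1]^n$, put $X(s)=\bigcup_iP_i([0,s_i])$ and $X'(t)=\bigcup_jP'_j([t_j,1])$. Given $s$, let $t_j$ be the last time that $P'_j$ is in $X(s)$, or $0$ if there is none. Then let $\tilde s_i$ be the first time that $P_i$ is in $X'(t)$, or $1$ if there is none. The map $s\mapsto\tilde s$ is order preserving, so it has a fixed point by the Knaster--Tarski theorem.

At a fixed point, $P_i([0,s_i))$ avoids $X'(t)$ and $P'_j((t_j,1])$ avoids $X(s)$. So if the segments $P_i([0,s_i])$ and $P'_j([t_j,1])$ meet, they do so only at $P_i(s_i)=P'_j(t_j)$. Each segment therefore meets at most one segment of the other family. A segment which meets none is a whole curve. If one family had such a segment then so would the other, and these two whole curves would be disjoint, contrary to our hypothesis. Thus the segments are perfectly matched.
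\end{proof}

A sequence of quads $G_1,\dots,G_k$ is a \emph{relay} if non-consecutive quads are disjoint and the following holds for $i<k$: every curve in $G_i$ from $G_{i-1}\cap G_i$ to the right side of $G_i$ meets every curve in $G_{i+1}$ between the left and right sides of $G_{i+1}$. For $i=1$ we use the left side of $G_1$ in place of $G_{i-1}\cap G_i$. Here ``left'' and ``right'' are the marked sides, wherever they lie in the plane.

\begin{lem}\label{lem-relay}
For a relay, there are $n$ disjoint paths in $\bigcup_iG_i$ from the left side of $G_1$ to the right side of $G_k$ with total cost at most $\sum_iT_n(G_i)$, provided that this sum is finite.
\end{lem}
\begin{proof}
Suppose we have such paths for $G_1,\dots,G_i$, each ending with a curve in $G_i$ from $G_{i-1}\cap G_i$ to the right side of $G_i$. Each of them meets every crossing of $G_{i+1}$. Splice them to optimal crossings of $G_{i+1}$ using Lemma~\ref{lem-link}. The switches occur in $G_i\cap G_{i+1}$, and every path is used once, so the induction continues.
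\end{proof}

\subsection{Bounds up to constants}\label{sec-rough}

\begin{lem}\label{lem-lln}
Let $X$ be an integrable function of $\A$, let $K\subset\C\setminus\{0\}$ be compact, and let $b>0$. Consider similarities $g_i(z)=z_i+sa_iz$, $1\le i\le m$, where $s>0$, $a_i\in K$, and $|z_i-z_j|\ge bs$ for $i\ne j$. Then $m^{-1}\sum_iX(g_i^{-1}\A)\to\E X$ in $L^1$ as $m\to\infty$, uniformly over these choices.
\end{lem}
\begin{proof}
By truncation and scaling, assume that $X$ is bounded and $s=1$. A measurable measure-preserving action of the similarity group is continuous on $L^2$. So the variables $X(a^{-1}\A)$, $a\in K$, form a compact subset of $L^2$, and mixing is uniform over them. Thus for each $\ep>0$, all but $O_\ep(m)$ of the covariances are at most $\ep$.
\end{proof}

Crossings of overlapping $3\times1$ rectangles can be joined by vertical crossings of unit squares. Hence (R3) gives $\E T_1(R_a)\le C(1+a)$. Using $n$ disjoint strips of width $1/(2n)$, we get
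\begin{equation}\label{eqn-crude}
\E T_n(R_a)\le C(1+a)n^2\qquad\text{for all $a>0$ and $n\ge1$.}
\end{equation}
The next lemma is the matching lower bound.

\begin{lem}\label{lem-rough}
There is a constant $c_1>0$ such that for each disk $B(z,r)$ the following holds with probability tending to $1$ as $k\to\infty$. Any $k$ disjoint paths which meet both $B(z,r)$ and $\C\setminus B(z,2r)$ have, in total, at least $c_1k^2$ junctions in $B(z,2r)$.
\end{lem}
\begin{proof}
By (R1), take $z=0$ and $r=1$. An arc of diameter greater than $s$ which comes within distance $s$ of $x$ has a sub-arc in $B(x,3s)$ of diameter greater than $s$. Therefore
\[
N(B(0,2),s)\le\sum_{x\in s\Z^2\cap B(0,2+s)}N(B(x,3s),s).
\]
By (R2) and Lemma~\ref{lem-lln}, there is a constant $C_0$ such that $N(B(0,2),1/(2j))\le C_0j^2$ with probability tending to $1$ as $j\to\infty$.

Choose $j$ disjoint closed concentric annuli in $\{1<|w|<2\}$, each of width $3/(4j)$. Each path has a sub-path crossing each annulus within it. This sub-path either contains a junction or is an arc of diameter greater than $1/(2j)$. So there are at least $kj-C_0j^2$ junctions. Take $j=\lfloor k/(2C_0)\rfloor$.
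\end{proof}

\subsection{The upper bound}\label{sec-upper}

Define
\begin{equation}\label{eqn-c}
\cc:=\liminf_{a\to\infty}\ \inf_{n\ge1}\ \frac{\E T_n(R_a)}{an^2},
\end{equation}
which is finite by \eqref{eqn-crude}.

\begin{prop}\label{prop-upper}
For every quad $Q$, we have $\E\bigl(T_n(Q)/n^2-\cc\lambda(Q)\bigr)_+\to0$. Moreover $\cc>0$.
\end{prop}
\begin{proof}
Uniformize $Q^t$ for a small $t>0$ and shrink the rectangle slightly. By Section~\ref{sec-def}, it then suffices to treat $Q=f(R_L)$, where $f$ is conformal on a neighborhood of $R_L$.

\medskip\noindent\emph{Step 1: a periodic relay.}
Fix a small $\theta>0$ and put $w=1+7\theta$. For $a\ge7$, a \emph{cell} consists of the four rectangles
\[
\begin{array}{ll}
[0,a]\times[0,1],&\text{crossed rightwards},\\
{[a-2,a-1]}\times[-\theta,1+4\theta],&\text{crossed upwards},\\
{[a-3,a+4]}\times[1+2\theta,1+3\theta],&\text{crossed rightwards},\\
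{[a+2,a+3]}\times[-\theta,1+4\theta],&\text{crossed downwards}.
\end{array}
\]
Consecutive translates of the cell by multiples of $a+1$ form a relay in the strip $\R\times(-2\theta,1+5\theta)$, which has width $w$. This remains true after perturbations much smaller than $\theta$.

Let $X$ be the sum of $T_m$ over the four rectangles. By \eqref{eqn-crude}, the last three contribute at most $C_\theta m^2$ to $\E X$, whatever $a$ and $m$ are. By \eqref{eqn-c} we can therefore fix a large $a$ and an $m$ such that $\E X\le(\cc+\theta)am^2$.

\medskip\noindent\emph{Step 2: following the level lines.}
Let $k=\lceil n/m\rceil$ and $s=1/(kw)$. Cut $\R\times(0,1)$ into $k$ strips of equal width. In each, place a copy of the periodic relay scaled by $s$, running from just left of $R_L$ to just right of it. The total number of cells is at most $(1+o(1))k^2Lw/a$.

Map each cell by the affine approximation of $f$ at a corner of that cell, which is a similarity. Pulled back by $f$, the resulting rectangles are within distance $O(s^2)$ of the original ones. So for large $n$ they form $k$ relays, and the pull-back of each stays inside its own strip. Lemma~\ref{lem-relay} now gives $km\ge n$ disjoint paths, each containing a crossing of $Q$. Their total cost is at most a sum of copies of $X$, one for each cell.

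Lemma~\ref{lem-lln} applies to this sum. Hence $T_n(Q)/n^2\le Lw(\cc+\theta)+\xi_n$, where $\xi_n\to0$ in $L^1$. Letting $\theta\to0$ proves the first assertion.

Finally, take a quad whose left side lies in $B(0,1)$ and whose right side lies outside $B(0,2)$. By Lemma~\ref{lem-rough}, $T_n\ge c_1n^2$ with probability tending to $1$. So $\cc>0$.
\end{proof}

\subsection{Long rectangles cannot be crossed cheaply}\label{sec-long}

Definition \eqref{eqn-c} bounds $T_n(R_a)$ from below only in expectation. The optimal crossings of a quad select their own locations and directions, so we need a bound which holds with probability tending to $1$.

\begin{prop}\label{prop-long}
For each $\delta>0$ there is an $a_0(\delta)$ such that for all $a\ge a_0(\delta)$,
\[
\P\bigl[T_n(R_a)\le(\cc-\delta)an^2\bigr]\to0\qquad\text{as }n\to\infty .
\]
\end{prop}
\begin{proof}
Choose $\theta>0$ so that $w=1+7\theta$ satisfies $\cc/w\ge\cc-\delta/2$. Fix $a\ge7$, and suppose that the probability is at least $p>0$ along a sequence of values of $n$. For $k\ge1$ consider the rectangle
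\[
H:=[0,k(a+4)]\times[-2\theta,1+5\theta],\qquad\lambda(H)=k(a+4)/w .
\]
It contains the translates of $R_a$ by $2+i(a+4)$ for $0\le i<k$. Call a translate \emph{cheap} if its value of $T_n$ is at most $(\cc-\delta)an^2$. Let $J$ be the number of cheap translates, so that $\E J\ge pk$.

We build a relay across $H$ in which the cheap translates alternate with $J+1$ \emph{connectors}. Suppose that one cheap translate ends at abscissa $x$ and the next begins at abscissa $y$. The connector between them is the union of the full-width piece $[x+1,y-1]\times[-2\theta,1+5\theta]$, the hook
\[
\bigl([x-2,x-1]\times[-\theta,1+3\theta]\bigr)\cup\bigl([x-2,x+1]\times[1+2\theta,1+3\theta]\bigr),
\]
and the mirror image of this hook at $y$. Its marked left and right sides are the bottom edges of the two hooks. The first connector has no left hook and starts at the left side of $H$. The last one ends in the same way at the right side of $H$. Each hook cuts across the adjacent cheap translate, so this is a relay.

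The extremal length of a quad is the least Dirichlet energy of a function equal to $0$ on its bottom side and $1$ on its top side. On a connector, use the function which is linear in the height, except in and near the hooks, where it is a fixed Lipschitz function. This shows that a connector whose full-width piece has length $l$ has extremal length at most $l/w+C_\theta$. These lengths add up to at most $k(a+4)-aJ$.

For fixed $k$ there are finitely many possible connectors $G$. Let $\xi_n$ be the sum over all of them of $(T_n(G)/n^2-\cc\lambda(G))_+$. Then $\E\xi_n\to0$ by Proposition~\ref{prop-upper}. By Lemma~\ref{lem-relay},
\begin{align*}
T_n(H)/n^2&\le J(\cc-\delta)a+\cc\bigl(\lambda(H)-aJ/w+C_\theta(J+1)\bigr)+\xi_n\\
&\le\cc\lambda(H)-J\bigl(\delta a/2-\cc C_\theta\bigr)+\cc C_\theta+\xi_n .
\end{align*}
Choose $a_0(\delta)\ge7$ so that $\delta a_0(\delta)/2-\cc C_\theta\ge1$. For $a\ge a_0(\delta)$, take expectations and let $n\to\infty$ along our sequence to get
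\[
\inf_n\frac{\E T_n(H)}{\lambda(H)n^2}\le\cc-\frac{pw}{a+4}+\frac{\cc C_\theta}{\lambda(H)} .
\]
As $k\to\infty$ this contradicts \eqref{eqn-c}.
\end{proof}

\subsection{The lower bound: proof of Theorem~\ref{thm-general}}\label{sec-lower}

Fix countable dense families of quads, of rectangles in arbitrary orientation, and of disks. Apply Propositions~\ref{prop-upper} and~\ref{prop-long} and Lemma~\ref{lem-rough}, a diagonal argument, and the Borel--Cantelli lemma. We find that any sequence of values of $n$ has a deterministic subsequence along which, almost surely, the following hold.
\begin{enumerate}
\item[(a)] For each quad $G$ in the family, $\limsup T_n(G)/n^2\le\cc\lambda(G)$.
\item[(b)] For all rational $\delta,q>0$ and each rectangle $R$ in the family with $\lambda(R)\ge a_0(\delta)$, we have $\liminf T_{\lfloor qn\rfloor}(R)/n^2\ge(\cc-\delta)\lambda(R)q^2$.
\item[(c)] For each rational $q>0$ and each disk in the family, the event of Lemma~\ref{lem-rough} with $k=\lfloor qn\rfloor$ occurs for all large $n$.
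\end{enumerate}
We fix such a sample and work along this subsequence. The rest of the argument is deterministic. By the approximation in Section~\ref{sec-def}, (a) extends to all quads.

Let $Q=\Psi([0,1]^2)$ be any quad. For each $n$ let $P_1,\dots,P_n$ be disjoint crossings of $Q$, ordered by their starting points from bottom to top, with total cost $O(n^2)$. Let $\mu_n$ put mass $n^{-2}$ at each of their junctions. We pass to further subsequences freely, and assume that the total cost divided by $n^2$ converges to some $\Lambda$ and that $\mu_n\to\mu$ weakly. Then $\mu(\C)=\Lambda$.

\medskip\noindent\emph{Step 1: a height function.}
Let $\Omega=\Psi((0,1)\times\R)$, a simply connected domain which does not contain the endpoints of the $P_i$. For $z\in\Omega\setminus P_i$, let $v_i(z)\in\{0,1\}$ be the intersection number modulo $2$ of $P_i$ with a curve in $\Omega$ from $z$ to the part of $\Omega$ below $Q$. Set $v_i=0$ on $P_i$, and let
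\[
u_n:=\frac1n\sum_{i=1}^nv_i .
\]
Then $u_n=0$ below $Q$ and $u_n=1$ above $Q$. On $P_i\cap\Omega$ we have $v_j=1$ exactly when $j<i$, so that
\begin{equation}\label{eqn-level}
u_n=(i-1)/n\qquad\text{on }P_i\cap\Omega .
\end{equation}

\medskip\noindent\emph{Step 2: compactness.}
Suppose that $B(z,3r)\subset\Omega$. The function $v_i$ is constant on $B(z,r)$ unless $P_i$ meets this disk. So at least $n\osc_{B(z,r)}u_n$ of the paths meet it, and all of them leave $B(z,3r)$. Applying (c) to a slightly larger disk from our family gives
\begin{equation}\label{eqn-osc}
\limsup_n\ \osc_{B(z,r)}u_n\le C\mu(B(z,3r))^{1/2}.
\end{equation}
Pass to a subsequence along which $u_n$ converges on a countable dense subset of $\Omega$ containing the atoms of $\mu$ in $\Omega$. By \eqref{eqn-osc}, $u_n$ then converges everywhere in $\Omega$ to a function $u$, which obeys the same oscillation bound. Covering a compact set $K\subset\Omega$ by small disks, we also get
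\begin{equation}\label{eqn-unif}
\limsup_n\ \sup_K|u_n-u|\le C\sup_{x\in K}\mu(\{x\})^{1/2}.
\end{equation}

The mollification of $u$ at scale $r$ has squared gradient at most $Cr^{-2}\mu(B(z,3r))$ at $z$. The integral of this bound over $z$ is at most $C\mu(\C)$, so $u\in W^{1,2}_{\rm loc}(\Omega)$. Also $\mu(B(z,3r))=O(r^2)$ as $r\to0$ for a.e.\ $z$. By Stepanov's theorem, $u$ is differentiable a.e., and its classical and weak gradients agree a.e.

\medskip\noindent\emph{Step 3: blow-up.}
We claim that the density of the absolutely continuous part of $\mu$ satisfies
\begin{equation}\label{eqn-density}
\frac{d\mu}{dz}\ge\cc\,|\nabla u|^2\qquad\text{a.e.\ in }\Omega .
\end{equation}
Let $z$ be a Lebesgue point of this density at which the singular part of $\mu$ has density zero and $u$ is differentiable, with gradient $p\ne0$. Fix a rational $\delta>0$ and $a>a_0(\delta)$. Consider the rectangle centered at $z$ with short sides of length $r$ parallel to $p$ and long sides of length $ar$. Let $R$ be a rectangle from our family within distance $o(r)$ of it, to be crossed lengthwise. Here $o(r)$ refers to $r\to0$, and $n$ is always large depending on $r$.

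The atoms of $\mu$ in $R$ have mass $o(r^2)$. By \eqref{eqn-unif} and differentiability,
\[
u_n=u(z)\pm|p|r/2+o(r)\qquad\text{uniformly on the two long sides of }R .
\]
So $v_i$ takes different values at the midpoints of the long sides for at least $n(|p|r-o(r))$ indices $i$. By \eqref{eqn-level}, at most $n\,o(r)$ of the paths meet a long side, and we discard those.

Each remaining path has odd intersection number with the segment joining the two midpoints. It enters and leaves $R$ only through the short sides, and an excursion in $R$ which returns to the side it came from has even intersection number. So the path has a sub-path which crosses $R$ lengthwise. The cost of this sub-path is at most one more than its number of junctions. Hence, for every positive rational $q<|p|r-o(r)$,
\[
T_{\lfloor qn\rfloor}(R)\le n+n^2\mu_n(R).
\]
Since $R$ is closed, (b) gives $\mu(R)\ge(\cc-\delta)a|p|^2r^2-o(r^2)$. The area of $R$ is $ar^2+o(r^2)$. Letting $r\to0$ and then $\delta\to0$ proves \eqref{eqn-density}.

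\medskip\noindent\emph{Step 4: the Dirichlet principle.}
For small $t>0$, the quad $Q^{-t}$ lies in $\Omega$, and $u$ equals $0$ near its bottom side and $1$ near its top side. Write $h_t=h_{Q^{-t}}$. In the uniformizing rectangle $h_t$ is the vertical coordinate, so integrating along vertical lines gives $\int\nabla u\cdot\nabla h_t=\lambda(Q^{-t})$. Together with \eqref{eqn-density} this yields
\begin{equation}\label{eqn-dirichlet}
\lambda(Q^{-t})+\int|\nabla(u-h_t)|^2=\int|\nabla u|^2\le\frac1{\cc}\int_\Omega\frac{d\mu}{dz}\,dz\le\frac\Lambda{\cc},
\end{equation}
where the first two integrals are over the interior of $Q^{-t}$. Letting $t\to0$, we obtain $\Lambda\ge\cc\lambda(Q)$. Applied to optimal crossings and combined with (a), this proves the first assertion of Theorem~\ref{thm-map}.

If the total cost is $(1+o(1))T_n(Q)$, then $\Lambda=\cc\lambda(Q)$. Now \eqref{eqn-dirichlet} shows that $\mu$ has no singular part and that $\nabla u=\nabla h_Q$ in the interior of $Q$. By \eqref{eqn-osc} and \eqref{eqn-unif}, $u$ is continuous and $u_n\to u$ locally uniformly. Since $0\le u\le1$ and $h_Q$ takes every value in $(0,1)$, we have $u=h_Q$ in the interior of $Q$. This limit does not depend on the further subsequences. So the second assertion of Theorem~\ref{thm-map} follows from \eqref{eqn-level}.

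Finally, fix $Q$. Every sequence of values of $n$ has a subsequence along which $T_n(Q)/n^2\to\cc\lambda(Q)$ a.s., so this convergence holds in probability. Proposition~\ref{prop-upper} upgrades it to convergence in $L^1$. \qed

\appendix

\section{Topological consequences}\label{sec-top}

\subsection{Non-simple CLE}

\begin{lem}\label{lem-extend}
Let $\A$ and $\A'$ be arc systems, each of which has a crossing of every rectangle in a dense family. Then any bijection $\psi:\bigcup\A\to\bigcup\A'$ which carries the arcs of $\A$ onto the arcs of $\A'$ extends to a homeomorphism of the sphere.
\end{lem}
\begin{proof}
By joining crossings of thin rectangles, we can find a chain separating the two boundary circles of any round annulus, and a chain following any polygonal curve as closely as we like.

Suppose that $x,y\in\bigcup\A$ lie in the same component of the complement of a compact set $E$. Then they lie on a chain which avoids $E$. To see this, take small arcs through $x$ and $y$, surround $x$ and $y$ by chains small enough to meet these arcs, and connect the two chains along a polygonal curve from $x$ to $y$.

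If $\psi$ is not uniformly continuous for the spherical metric, there are $x_j,y_j\to z$ with $\psi(x_j)\to a$ and $\psi(y_j)\to b\ne a$. We may assume that $a\ne\infty$. Take two disjoint chains of $\A'$ separating $a$ from $b$. Their preimages are disjoint chains of $\A$, so one of them, say $E$, avoids $z$. For large $j$, the points $x_j$ and $y_j$ lie on a chain which avoids $E$. Its image joins $\psi(x_j)$ to $\psi(y_j)$ and avoids $\psi(E)$, a contradiction.

Thus $\psi$, and likewise $\psi^{-1}$, is uniformly continuous. Both are defined on dense subsets of the sphere, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rigid}]
Choose one subsequence for which Theorem~\ref{thm-map} holds for both $\Gamma$ and $\Gamma'$, with constants $\cc$ and $\cc'$. By Lemma~\ref{lem-extend}, a bijection as in the statement extends to a homeomorphism $\psi$ of the sphere.

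Let $Q$ be a quad in $\C$ which avoids $\psi^{-1}(\infty)$. The value of $T_n(Q)$ for $\Gamma$ equals that of $T_n(\psi(Q))$ for $\Gamma'$. Hence $\cc\lambda(Q)=\cc'\lambda(\psi(Q))$. The same identity for $Q^*$ gives $\cc=\cc'$ and $\lambda(\psi(Q))=\lambda(Q)$.

A homeomorphism which preserves the extremal length of every quad is conformal or anticonformal \cite[Chapter I, Section 5]{LV}. The two excluded points are removable, so $\psi$ or $\ol\psi$ is a M\"obius transformation. Such maps preserve Hausdorff dimension, and the loops of $\CLE_\kappa$ have dimension $1+\kappa/8$ \cite{Bef}. Hence $\kappa=\kappa'$.
\end{proof}

\subsection{Simple CLE}

\begin{proof}[Proof of Proposition~\ref{prop-simple}]
In each ensemble fix a loop $\gamma$, and call its two complementary disks the \emph{holes of depth $0$}. The holes of depth $j+1$ are the maximal disks bounded by loops lying inside a hole of depth $j$. The loops are simple and disjoint, and only finitely many have spherical diameter above any given positive number. So every loop bounds a hole, and the largest diameter of a hole of depth $j$ tends to $0$ as $j\to\infty$.

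Removing the holes of depth $j+1$ from a closed hole of depth $j$ leaves a $\CLE$ carpet, which is a Sierpi\'nski carpet \cite{SW}. Whyburn's theorem \cite{Why} states that a homeomorphism between peripheral circles of two Sierpi\'nski carpets extends to the carpets. It then extends across the remaining complementary disks by the Schoenflies theorem.

Start with a homeomorphism $\psi_0$ of the sphere which matches the two chosen loops. Obtain $\psi_{j+1}$ by modifying $\psi_j$ inside each hole of depth $j$, using Whyburn's theorem, so that it matches the holes of depth $j+1$. Each $\psi_{j+1}$ is a homeomorphism, because the diameters of the holes of depth $j$ form a null sequence in both ensembles. All later modifications take place within holes of depth $j$, so the maps $\psi_j$ and their inverses converge uniformly. The limit is a homeomorphism which matches all the loops.
\end{proof}

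\end{document}
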